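\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\R}{{\rm R}}
\newcommand{\re}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{{\rm H}}
\newcommand{\CF}{{\rm CF}}
\newcommand{\RR}{\mathcal R}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\ii}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Tab}{\operatorname{Tab}}

\title{Determining All the Homology Groups of Semi-algebraic Sets\\
from Signs of Polynomials of Degree $d^{O(k)}$}
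\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an analogue of Sturm's theorem for homology. The integral homology groups of a semi-algebraic subset of $\R^k$, defined by $s$ polynomials of degree at most $d$, are determined by the signs of universal polynomials of degree $d^{O(k)}$ in the coefficients. The exponent is optimal up to a constant factor. For locally closed formulas, $(sd)^{O(k)}$ such polynomials suffice, and they can be evaluated with $(sd)^{O(k)}$ arithmetic operations. Hence all the Betti numbers and torsion coefficients are computed by algebraic computation trees of depth $(sd)^{O(k)}$. The previous published bounds were $(sd)^{k^{O(\ell)}}$ for the first $\ell$ groups and $(sd)^{2^{O(k)}}$ for all of them. The table that translates signs into groups does not depend on the coefficients, but our bound on the time needed to build it is doubly exponential. The proof shows, using Floer homology, that the homology of the real set depends only on the homotopy class of a path in the complement of the complex discriminant.
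\end{abstract}

\section{Introduction}

Fix a real closed field $\R$ and integers $k,s\ge1$, $d\ge2$. We identify a list $\PP=(P_1,\dots,P_s)$ of polynomials of degree at most $d$ in $\R[X_1,\dots,X_k]$ with its vector of $N=s\binom{d+k}{k}$ coefficients. A \emph{formula} $\Phi$ is a Boolean combination of the symbols $P_j>0$, $P_j<0$, $P_j=0$. Together with a list $\PP$ it defines a semi-algebraic set $\RR(\Phi,\PP)\subset\R^k$. A formula is \emph{closed} if it is built from $P_j\ge0$, $P_j\le0$, $P_j=0$ by conjunctions and disjunctions. It is \emph{locally closed} if it has the form $\Phi_1\wedge\neg\Phi_2$ with $\Phi_1,\Phi_2$ closed, where either part may be absent. The Betti numbers of $\RR(\Phi,\PP)$ are at most $(sd)^{O(k)}$, and its emptiness can be decided with $(sd)^{O(k)}$ arithmetic operations \cite{BPR06}. A central question of algorithmic semi-algebraic geometry is whether the homology can be found at a comparable cost.

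Triangulation gives all the homology groups with $(sd)^{2^{O(k)}}$ operations. Basu, Pollack and Roy \cite{BPR08} computed the first Betti number in singly exponential time. Basu \cite{B06} then computed the first $\ell$ Betti numbers with complexity $(sd)^{k^{O(\ell)}}$, and Basu and Karisani \cite{BK} obtained the homotopy type up to dimension $\ell$ within the same bound. These methods are recursive, and the degrees grow at every level, so that they become doubly exponential in the middle dimensions. The numerical algorithms of \cite{BCL19,BCT20} treat all dimensions, but their cost depends on a condition number and is unbounded in the worst case. For sets depending on parameters, Basu and Vorobjov \cite{BV07} and Basu \cite{B15} control the topology of the fibres with bounds that are exponential also in the number of parameters. When all $N$ coefficients are parameters, these bounds are again doubly exponential in $k$.

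In one variable, Sturm's theorem reads the number of real roots from the signs of a few polynomials in the coefficients. We prove the corresponding statement for the homology groups in any number of variables.

\begin{theorem}[Main Result]\label{thm:main}
There is a family $\FF\subset\Z[Y_1,\dots,Y_N]$, depending only on $k,d,s$, with the following properties.
\begin{enumerate}
\item The degrees of its members are bounded by $d^{O(k)}$.
\item It has $(sd)^{O(k)}$ members, and all of them can be evaluated with $(sd)^{O(k)}$ additions, subtractions and multiplications.
\item If every member of $\FF$ has the same sign at $\PP$ as at $\PP'$, where $\PP,\PP'\in\R^N$, then
\[
\HH_i(\RR(\Phi,\PP);\Z)\cong\HH_i(\RR(\Phi,\PP');\Z)
\]
for every locally closed formula $\Phi$ and every $i\ge0$.
\end{enumerate}
For each $0\le\ell\le k$ there is also a family for which (3) holds for arbitrary formulas and all $i\le\ell$. It satisfies (1) as stated, and (2) with $s^{O(k)}d^{O(k(\ell+1))}$ in place of $(sd)^{O(k)}$.
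\end{theorem}

All implied constants are absolute. No smoothness, boundedness or general position is assumed. When $s>k$, every family satisfying (3) has a member of degree at least $(k+1)d^k$ (Proposition \ref{prop:lower}), so the exponent in (1) has the right order.

\begin{corollary}\label{cor:tree}
For a locally closed formula $\Phi$, all the groups $\HH_i(\RR(\Phi,\PP);\Z)$ are computed from $\PP$ by an algebraic computation tree of depth $(sd)^{O(k)}$. For $d\ge\max(s,k^2)$ this depth is polynomial in the input size $N$.
\end{corollary}

\begin{corollary}\label{cor:param}
Let $S\subset\R^p\times\R^k$ be defined by any formula in $s$ polynomials of degree at most $d$. The set of $y\in\R^p$ for which the fibre $S_y$ has prescribed homology groups is defined by a quantifier-free formula of degree $d^{O(k)}$, independently of $p$ and $s$.
\end{corollary}

Thus a condition on the homology of the fibre can be eliminated within the degree bound known for one block of existential quantifiers.

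We do \emph{not} obtain a uniform algorithm with total running time $(sd)^{O(k)}$. That bound covers every operation that involves the input coefficients. Translating the resulting signs into groups is a discrete problem, for which we only prove the bound $2^{(sd)^{O(k)}}$ (see Sections \ref{sec:main} and \ref{sec:practical}).

The proof has a topological part and an algebraic part. The topological part is the main contribution. To a real list of forms we attach a path in the space of complex lists in general position, and we show that the homotopy class of this path determines the integral homology of the real sets (Theorem \ref{thm:path}). To do this we carry the real sphere along the path, as a Lagrangian submanifold that avoids the moving complex hypersurfaces, and recover the homology from a Floer complex. The algebraic part shows that the homotopy class is determined by a braid with $(sd)^{O(k)}$ strands. Describing a braid involves only three real variables. The recursion of depth $\ell$ in \cite{B06} is thereby replaced by a fixed number of elimination steps.

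Several ideas come from earlier work. Complex monodromy has been used to study Euler characteristics and Morse indices of real sets by McCrory and Parusi\'nski \cite{MP97} and by Vassiliev \cite{V02}. Biran and Cornea \cite{BC} study real loci of Lefschetz fibrations by Floer theory in characteristic two. Floer homology of spheres moved by monodromy appears in the work of Khovanov and Seidel \cite{KS02}. Filtering a Floer complex by intersection numbers with divisors is the device behind knot Floer homology \cite{OS04,R03}. Encoding paths by braids is the method of Zariski, van Kampen and Moishezon \cite{M81}. We have not found Theorem \ref{thm:path} in the literature.

Section \ref{sec:prelim} fixes notation, and Section \ref{sec:floer} recalls Floer complexes and introduces their filtration. Section \ref{sec:paths} proves the topological theorem. Section \ref{sec:algo} contains the algebraic tools. Section \ref{sec:main} proves the results stated above, and Section \ref{sec:practical} discusses what remains to be done.

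\section{Mathematical Preliminaries}\label{sec:prelim}

Homology has integer coefficients throughout. We work over $\re$ and $\C$, and pass to other real closed fields in Section \ref{sec:main}. We write $\ii=\sqrt{-1}$.

\subsection{Replacement by compact sets}

The first statement is a standard consequence of Hardt's triviality theorem and of the triangulation of semi-algebraic functions (see \cite[Chapter 9]{BCR} and \cite{BPR06}).

\begin{proposition}\label{prop:small}
Let $f$ be a continuous semi-algebraic function on a semi-algebraic set $X$, and let $\delta>0$ be small enough. Then $\{f\ge\delta\}$ is homotopy equivalent to $\{f>0\}$. If $X$ is compact, then $\{f\le\delta\}$ is homotopy equivalent to $\{f\le0\}$.
\end{proposition}

For an arbitrary formula, write $S=\RR(\Phi,\PP)$ as the union of the realizations of those sign conditions on $\PP$ that satisfy $\Phi$. In each sign condition replace $P_j>0$, $P_j<0$, $P_j=0$ by $P_j\ge\delta$, $P_j\le-\delta$, $|P_j|\le\eps$ respectively, and add the condition $\delta|x|^2\le1$. Let $S_{\delta,\eps}$ be the union of the resulting sets. By compactness, sign conditions with empty realization contribute nothing when $\eps\ll\delta$. Here $\eps\ll\delta$ means that $\eps$ is sufficiently small once $\delta$ and all larger parameters have been chosen.

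\begin{theorem}[{Gabrielov and Vorobjov \cite[Lemma 1.9, Theorem 1.10]{GV09}}]\label{thm:GV}
For $m\ge1$ and $0<\eps_0\ll\delta_0\ll\dots\ll\eps_m\ll\delta_m\ll1$, the compact set $\bigcup_{j=0}^mS_{\delta_j,\eps_j}$ has the same homology groups as $S$ in dimensions $0,\dots,m-1$.
\end{theorem}

\subsection{Forms on the sphere}

From here until the proof of Theorem \ref{thm:main} we assume that $k\ge2$ and that $d$ is even. Put
\[
q=X_0^2+\dots+X_k^2,\qquad Q=\{x\in\C^{k+1}\mid q(x)=1\},\qquad \Sigma=Q\cap\re^{k+1}.
\]
Let $V$ be the space of lists $P=(P_1,\dots,P_s)$ of complex forms of degree $d$ in $X_0,\dots,X_k$. For $P\in V$ let $D(P)=\{x\in Q\mid P_1(x)\cdots P_s(x)=0\}$.

\begin{definition}\label{def:general}
A list $P\in V$ is in \emph{general position} if for every $I\subset\{1,\dots,s\}$:
\begin{enumerate}
\item the differentials $dP_j$, $j\in I$, are linearly independent at every non-zero common zero of the $P_j$, $j\in I$;
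\item the differentials $dq$ and $dP_j$, $j\in I$, are linearly independent at every non-zero common zero of $q$ and the $P_j$, $j\in I$.
\end{enumerate}
We denote the set of such lists by $U$.
\end{definition}

The set $U$ is Zariski open, invariant under non-zero scalars, and non-empty by Bertini's theorem. At a zero $x$ of $P_j$, Euler's identity shows that $dP_j$ vanishes on the vector $x$. Hence at points of $Q$ the differentials in (1) remain independent on $T_xQ$. If $P$ and $x$ are real, they remain independent on $T_x\Sigma$.

A subset $A\subset\{0,1\}^s$ is a \emph{lower set} if it is closed downwards for the coordinatewise order. For real $P$ and $x\in\Sigma$, let $\lambda^P(x)\in\{0,1\}^s$ have $j$-th coordinate $0$ if $P_j(x)\le0$ and $1$ otherwise. For a lower set $A$ put
\[
S(P,A)=\{x\in\Sigma\mid\lambda^P(x)\in A\}=\bigcup_{a\in A}\ \bigcap_{j:\,a_j=0}\{P_j\le0\}.
\]
These are exactly the subsets of $\Sigma$ obtained from the sets $\{P_j\le0\}$ by unions and intersections.

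\subsection{K\"ahler forms on the quadric}

Let $J$ be the complex structure of $Q$. By a \emph{potential} we mean a smooth strictly plurisubharmonic function $\psi$ on $Q$ that is invariant under complex conjugation and equals $|x|^2$ plus a constant outside a compact set. It defines an exact symplectic form $\omega=-d(d\psi\circ J)$ and a metric $\langle u,v\rangle=\omega(u,Jv)$. Conjugation reverses $\omega$, so $\Sigma$ is Lagrangian.

\begin{lemma}\label{lem:potential}
Let $f_1,\dots,f_r$ be smooth functions on $\Sigma$ such that, at each point, those that vanish have independent differentials. There are a potential and a number $\eta>0$ such that, for the induced metric on $\Sigma$,
\begin{equation}\label{eq:orth}
\nabla f_j\ne0\ \text{ where }|f_j|\le\eta,\qquad
\langle\nabla f_j,\nabla f_l\rangle=0\ \text{ where }|f_j|,|f_l|\le\eta\quad(j\ne l).
\end{equation}
\end{lemma}

\begin{proof}
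Cover $\Sigma$ by finitely many charts, in each of which every $f_j$ is either a coordinate or bounded away from zero. Average the Euclidean inner products on the cotangent spaces by a partition of unity. This gives a metric $\mu$ satisfying \eqref{eq:orth} for small $\eta$. It remains to induce a constant multiple of $\mu$.

A point $x=a+\ii b$ of $Q$, with $a,b$ real, satisfies $a\cdot b=0$ and $|x|^2=1+2|b|^2$. Put $\psi_0(x)=\mu_{a/|a|}(b,b)$. Along $\Sigma$ the Levi form of $\psi_0$ is a constant positive multiple of the Hermitian extension of $\mu$. So $\psi_0$ is strictly plurisubharmonic on $\{|x|^2\le1+2\delta\}$ for some $\delta>0$. Let $\chi$ be a compactly supported function of $|x|^2$ equal to $1$ on this set. Let $h$ be smooth and convex, zero on $(-\infty,1+\delta]$, with $h'>0$ elsewhere and $h'=1$ near $+\infty$. Then $\psi=c\chi\psi_0+h(|x|^2)$ is the required potential for small $c>0$.
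\end{proof}

\section{Floer Complexes}\label{sec:floer}

Fix a potential. A \emph{Lagrangian sphere} is an embedded Lagrangian $k$-sphere in $(Q,\omega)$. As $k\ge2$, it is exact, has a unique spin structure, and admits a grading with respect to the standard holomorphic volume form of $Q$. Families of spheres are given by embeddings that vary continuously in the $C^\infty$ topology.

\subsection{The Floer complex}

Let $L_0,L_1$ be graded Lagrangian spheres, and let $O\supset L_0\cup L_1$ be open. A \emph{Floer datum supported in $O$} consists of functions $H_t$ and $\omega$-compatible almost complex structures $J_t$, $t\in[0,1]$, with $H_t=0$ and $J_t=J$ outside a compact subset of $O$. A \emph{chord} is a trajectory $y:[0,1]\to Q$ of the Hamiltonian vector field $X_{H_t}$ from $L_0$ to $L_1$. Chords lie in $O$, and are required to be non-degenerate. A \emph{strip} from $y_-$ to $y_+$ is a map $u:\re\times[0,1]\to Q$ with
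\begin{equation}\label{eq:floer}
\partial_\sigma u+J_t(\partial_tu-X_{H_t})=0,\qquad u(\sigma,0)\in L_0,\quad u(\sigma,1)\in L_1,\quad u(\pm\infty,\cdot)=y_\pm .
\end{equation}
Exactness excludes bubbling, and the maximum principle for $|x|^2$ confines strips to a compact set. We are therefore in the classical setting of Floer theory. We use the following two results. For the first see \cite{F88} and \cite[Sections 8, 11, 12]{S08}, with \cite{FHS95} for transversality and \cite[Chapter 8]{FOOO} for signs.

\begin{theorem}\label{thm:floer}
\begin{enumerate}
\item For a generic datum supported in $O$, the chords freely generate a finite graded complex $\CF(L_0,L_1)$ over $\Z$. The coefficient of $y_-$ in $\partial y_+$ is a signed count of strips from $y_-$ to $y_+$. If $L_0,L_1$ are transverse, one may take $H=0$.
\item The complexes of two such data are homotopy equivalent. The equivalences and homotopies are given in the same way by counting solutions of \eqref{eq:floer} for $\sigma$-dependent data supported in $O$. If $H=0$ for both data, one may keep $H=0$ throughout.
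\item If $L_0$ and $L_1$ are moved by Hamiltonian isotopies supported in $O$, the induced change of variables in \eqref{eq:floer} gives a datum supported in $O$ for the new pair, with the same complex.
\end{enumerate}
\end{theorem}

Identify a neighbourhood of $\Sigma$ symplectically with a neighbourhood of the zero section in $T^*\Sigma$, in such a way that the fibres are tangent to $J(T\Sigma)$ along $\Sigma$. For a Morse function $g$ on $\Sigma$ and small $\tau\ge0$, let $e_\tau:\Sigma\to Q$ be the section $\pm\tau\,dg$, with the sign for which
\begin{equation}\label{eq:velocity}
\partial_\tau e_\tau|_{\tau=0}=J\nabla g .
\end{equation}
Fix a grading of $\Sigma$, and grade $\Gamma_\tau=e_\tau(\Sigma)$ by continuity. For $\tau>0$ the spheres $\Sigma$ and $\Gamma_\tau$ meet transversally at the critical points of $g$. When $H=0$, Stokes' theorem shows that a strip from $p_-$ to $p_+$ has area $\tau(g(p_+)-g(p_-))$. We use the homological degree, which is $k$ minus the degree in \cite{S08}.

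\begin{theorem}[Floer \cite{F89}; see also \cite{Oh96}]\label{thm:morse}
For small $\tau>0$ there is a regular datum with $H=0$ for which $\CF(\Sigma,\Gamma_\tau)$, with its basis of critical points, is a Morse complex of $g$.
\end{theorem}

\begin{corollary}\label{cor:action}
Let $\tau>0$ be small and let $c$ be a regular value of $g$. For every generic datum with $H=0$, the critical points with $g<c$ span a subcomplex of $\CF(\Sigma,\Gamma_\tau)$ with homology $\HH_*(\{g\le c\})$.
\end{corollary}

\begin{proof}
For the datum of Theorem \ref{thm:morse} this is Morse theory. When $H=0$, all the solutions counted in Theorem \ref{thm:floer}(1),(2), taken with $O=Q$, have non-negative area. So the differentials, equivalences and homotopies preserve the subcomplex.
\end{proof}

\subsection{The filtration by levels}

\begin{definition}
A \emph{marked sphere} for $P\in V$ is a graded Lagrangian sphere $L\subset Q\setminus D(P)$, together with a continuous branch on $L$ of each of the functions $\arg P_1,\dots,\arg P_s$.
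\end{definition}

Markings exist because $L$ is simply connected. They extend uniquely by continuity when $P$ and $L$ vary over an interval or a square.

Let $L_0,L_1$ be marked spheres for $P$, and take a generic datum supported in $Q\setminus D(P)$. Given a chord $y$, continue the branch of $\arg P_j$ on $L_0$ along $y$, and let $\theta_j$ be its value at $y(1)$. Let $\theta'_j$ be the value at $y(1)$ of the branch on $L_1$. The \emph{level} of $y$ is the vector $\lambda(y)\in\Z^s$ with coordinates
\[
\lambda_j(y)=1+\frac{\theta_j-\theta'_j}{2\pi}.
\]
For a lower set $A$, let $\CF_A\subset\CF(L_0,L_1)$ be spanned by the chords $y$ such that $\lambda(y)\le a$ for some $a\in A$.

\begin{proposition}\label{prop:invariance}
$\CF_A$ is a subcomplex. Up to isomorphism, its homology $\HH_A(P;L_0,L_1)$ is independent of the datum, and is constant when $P$ and the marked spheres $L_0,L_1$ vary continuously.
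\end{proposition}

\begin{proof}
Let $u$ be a solution from $y_-$ to $y_+$ for a possibly $\sigma$-dependent datum supported in $Q\setminus D(P)$. The zeros of $P_j\circ u$ form a compact subset of the interior of the strip, and $P_j\circ u$ is holomorphic near them. The set of points near which $P_j\circ u$ vanishes identically is then open and closed, hence empty. So the zeros are isolated and have positive multiplicity. The winding number of $P_j\circ u$ around the boundary of the compactified strip is $\lambda_j(y_+)-\lambda_j(y_-)$. Therefore $\lambda(y_-)\le\lambda(y_+)$. It follows that all the maps in Theorem \ref{thm:floer}(1),(2) preserve $\CF_A$. This proves the first two assertions.

For the last assertion it is enough to prove local constancy. Choose an open set $O\supset L_0\cup L_1$ whose closure is compact and disjoint from $D(P)$, and choose the datum to be supported in $O$. The closure of $O$ is disjoint from $D(P')$ for $P'$ near $P$. A Lagrangian sphere near $L_0$ or $L_1$ is the graph of a small closed, hence exact, one-form. So it is reached by a small Hamiltonian isotopy supported in $O$. Theorem \ref{thm:floer}(3) identifies the complexes before and after the change. The levels are integers that vary continuously during the change, so they are preserved.
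\end{proof}

\section{Complexes associated to paths of polynomials}\label{sec:paths}

Fix a real list $G\in U$ all of whose members are positive on $\Sigma$. To a real list $P$ we attach the path
\[
c_P(\theta)=\sin\theta\cdot P+\ii\cos\theta\cdot G,\qquad 0\le\theta\le\pi ,
\]
from $\ii G$ to $-\ii G$. Up to positive factors, which affect neither divisors nor arguments, this is the line $P+\ii tG$ with $t$ decreasing from $+\infty$ to $-\infty$.

\begin{theorem}\label{thm:path}
Let $P,P'$ be real lists. Suppose that $c_P$ and $c_{P'}$ lie in $U$ and are homotopic in $U$ with fixed end points. Then $\HH_*(S(P,A))\cong\HH_*(S(P',A))$ for every lower set $A$.
\end{theorem}

The idea of the proof is the following. For $t\ne0$ the divisor $D(P+\ii tG)$ misses $\Sigma$. We write $\Sigma^+$ for $\Sigma$ marked with arguments in $(0,\pi)$ when $t>0$, and $\Sigma^-$ for $\Sigma$ marked with arguments in $(-\pi,0)$ when $t<0$. As $t$ passes through zero, the divisor sweeps across $\Sigma$ along the real hypersurfaces. We push $\Sigma^+$ ahead of it, onto the graph of the differential of a Morse function. The Floer complex of $\Sigma^-$ and this graph computes Morse homology, and the levels record the signs of $P$ at the critical points. On the other hand, the result of pushing a sphere along a path in $U$ depends only on the homotopy class of the path.

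\subsection{Example}

Take $k=d=2$, $s=1$ and $A=\{0\}$. A quadratic form is in $U$ exactly when its eigenvalues are non-zero and distinct. Let $G$ be diagonal, and let $P=\mu_0X_0^2+\mu_1X_1^2+\mu_2X_2^2$ be real and in $U$, with $n$ negative coefficients. Along $c_P$ the argument of the $j$-th eigenvalue changes by $\pi$ if $\mu_j<0$ and by $-\pi$ if $\mu_j>0$. So the argument of the determinant changes by $(2n-3)\pi$, and the class of $c_P$ determines $n$.

Here $P$ itself can serve as the Morse function. The Floer complex has six generators, which correspond to two points, two arcs and two hemispheres. The $2n$ generators of level $0$ compute the homology of a sphere of dimension $n-1$, which is the homotopy type of $S(P,A)$.

\subsection{Moving spheres along homotopies}

This is where general position over $\C$ is used. The function $\varphi$ below is a standard exhausting function on the complement of a divisor (compare \cite{CE12}).

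\begin{proposition}\label{prop:lift}
Let $(r,t)\mapsto P^{r,t}$ be a smooth map from $[0,1]^2$ to $U$. Every continuous family of marked spheres for $P^{r,0}$, $r\in[0,1]$, extends to a continuous family of marked spheres for $P^{r,t}$ over the square.
\end{proposition}

\begin{proof}
On $W=\{(x,r,t)\mid x\in Q\setminus D(P^{r,t})\}$ consider
\[
\varphi(x,r,t)=\varphi_{r,t}(x)=\psi(x)-\sum_{j=1}^s\log|P_j^{r,t}(x)|.
\]
Its sublevel sets are compact. The logarithms are pluriharmonic, so $\omega=-d(d\varphi_{r,t}\circ J)$. Since $\omega(\nabla\varphi_{r,t},\cdot)=-d\varphi_{r,t}\circ J$, the Lie derivative of $\omega$ along $\nabla\varphi_{r,t}$ equals $\omega$.

We claim that the set of points of $W$ where $d\varphi_{r,t}=0$ is compact. If not, there is a sequence $(x_n,r_n,t_n)$ of such points for which the lists $P^{r_n,t_n}$ converge to some $P^*\in U$ and one of the two cases below holds. In each case we find $v_n\in T_{x_n}Q$ with $d\varphi_{r_n,t_n}(v_n)\ne0$ for large $n$. We write $P_j$ for $P_j^{r_n,t_n}$.

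\emph{Case 1: $x_n\to x\in D(P^*)$.} Let $I\ne\emptyset$ be the set of $j$ with $P^*_j(x)=0$. By Definition \ref{def:general}(1) there are $v_n\in T_{x_n}Q$ with $v_n\to0$ and $dP_j(v_n)=P_j(x_n)$ for $j\in I$. Then $d\varphi_{r_n,t_n}(v_n)\to-\#I$.

\emph{Case 2: $|x_n|\to\infty$ and $y_n=x_n/|x_n|\to y$.} Then $q(y)=0$. Let $I$ be the set of $j$ with $P_j^*(y)=0$. By Definition \ref{def:general}(2) there are bounded vectors $w_n$ with $(dq)_{y_n}(w_n)=2$ and $(dP_j)_{y_n}(w_n)=0$ for $j\in I$. The vector $v_n=x_n-w_n/|x_n|$ is tangent to $Q$ at $x_n$. By Euler's identity, $dP_j(v_n)/P_j(x_n)$ equals the degree of $P_j$ for $j\in I$, and differs from it by $O(|x_n|^{-2})$ for $j\notin I$. Hence $d\varphi_{r_n,t_n}(v_n)=2|x_n|^2+O(1)$. The claim follows.

Choose $M$ larger than the values of $\varphi$ on this compact set and on the given spheres. The set $\{\varphi=M\}$ is compact and $\nabla\varphi_{r,t}$ does not vanish on it. So there is $K>0$ with $\partial_t\varphi-K|\nabla\varphi_{r,t}|^2<0$ on $\{\varphi=M\}$. Solutions of
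\[
\frac{dx}{dt}=-K\,\nabla\varphi_{r,t}(x)
\]
that start in $\{\varphi<M\}$ therefore stay there, and exist for $0\le t\le1$. This flow multiplies $\omega$ by $e^{-Kt}$, so it carries Lagrangian spheres to Lagrangian spheres. Apply it to the given family, and extend the markings by continuity.
\end{proof}

\subsection{Crossing the real locus}

\begin{lemma}\label{lem:g}
Let $P$ be a real list whose members satisfy \eqref{eq:orth} on $\Sigma$, and let $S=S(P,A)$. There is a Morse function $g$ on $\Sigma$ such that:
\begin{enumerate}
\item $\langle\nabla g,\nabla P_j\rangle>0$ where $|P_j|\le\eta/2$;
\item a critical point $p$ has $g(p)<1/2$ if $p\in S$, and $g(p)>1/2$ if $p\notin S$;
\item $\{g\le1/2\}$ is homotopy equivalent to $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be the multi-affine function on $[0,1]^s$ that equals $0$ on $A$ and $1$ at the other vertices. As $A$ is a lower set, $\partial_jf\ge0$ for all $j$. Let $h$ be a smooth function equal to $0$ on $(-\infty,-\eta]$ and to $1$ on $[\eta,\infty)$, with $h'>0$ in between. Put
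\[
g_0=f(h(P_1),\dots,h(P_s))+\frac1{4s}\sum_jh(P_j).
\]
Where $|P_j|<\eta$, condition \eqref{eq:orth} gives
\[
\langle\nabla g_0,\nabla P_j\rangle=\Bigl(\partial_jf+\frac1{4s}\Bigr)h'(P_j)\,|\nabla P_j|^2>0 .
\]
At a critical point of $g_0$ we thus have $|P_j|\ge\eta$ for all $j$. Such a point either lies in the interior of $S$ and has $g_0\le1/4$, or lies outside $S$ and has $g_0\ge1$. Hence every Morse function $g$ that is sufficiently $C^1$-close to $g_0$ satisfies (1) and (2).

By (1), the forward flow of $-\nabla g$ preserves each set $\{P_j\le0\}$, and hence preserves $S$ and its interior. It also preserves $\{g\le1/2\}$. Every trajectory converges to a critical point, and no $P_j$ vanishes at a critical point. By (2), a trajectory starting in $S$ enters $\{g<1/2\}$, and one starting in $\{g\le1/2\}$ enters the interior of $S$. By compactness, the flow for a sufficiently long time maps each of $S$ and $\{g\le1/2\}$ into the other. The flow also gives homotopies from both composites to the identity.
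\end{proof}

\begin{proposition}\label{prop:cross}
Let $P$ be a real list whose members satisfy \eqref{eq:orth}, and suppose that $c_P$ lies in $U$. For every lower set $A$ there is a continuous family of marked spheres over a reparametrization of $c_P$, starting with $\Sigma^+$ at $\ii G$ and ending with a marked sphere $L_P$ at $-\ii G$, such that
\[
\HH_A(-\ii G;\Sigma^-,L_P)\cong\HH_*(S(P,A)).
\]
\end{proposition}

\begin{proof}
Take $g$ from Lemma \ref{lem:g}. By \eqref{eq:velocity}, uniformly for $x\in\Sigma$,
\[
(P_j+\ii tG_j)(e_\tau(x))=P_j(x)+\ii\bigl(\tau\langle\nabla g,\nabla P_j\rangle(x)+tG_j(x)\bigr)+O\bigl(\tau(\tau+|t|)\bigr).
\]
Let $\tau_0>0$ be small, and let $\tau,t\in[0,\tau_0]$ be not both zero. The imaginary part of this expression is positive where $|P_j(x)|\le\eta/2$, and its real part is non-zero elsewhere. So $\Gamma_\tau$ misses $D(P+\ii tG)$. By compactness $\Gamma=\Gamma_{\tau_0}$ also misses $D(P+\ii tG)$ for $-\beta\le t\le0$, for some $\beta>0$.

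The family has four stages.
\begin{enumerate}
\item Keep $\Sigma^+$ while $t$ decreases from $+\infty$ to $\tau_0$.
\item Keep $t=\tau_0$ and move $\Sigma$ to $\Gamma$ through the spheres $\Gamma_\tau$.
\item Keep $\Gamma$ while $t$ decreases to $-\beta$.
\item Continue along the rest of $c_P$ by Proposition \ref{prop:lift}.
\end{enumerate}
Throughout the last stage $\Sigma^-$ is also a marked sphere. So Proposition \ref{prop:invariance} gives
\[
\HH_A(-\ii G;\Sigma^-,L_P)\cong\HH_A(P-\ii\beta G;\Sigma^-,\Gamma).
\]

We compute the right side with $H=0$. The chords are the critical points $p$ of $g$, and these do not move during the first three stages. The branch on $\Gamma$ at $p$ is therefore obtained by following the argument of $P_j(p)+\ii tG_j(p)$, which starts at $\pi/2$, as $t$ decreases to $-\beta$. If $P_j(p)>0$, it ends in $(-\pi/2,0)$ and agrees with the branch on $\Sigma^-$. If $P_j(p)<0$, it ends in $(\pi,3\pi/2)$ and exceeds that branch by $2\pi$. Thus $\lambda(p)=\lambda^P(p)$.

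It follows that $\CF_A$ is spanned by the critical points in $S(P,A)$, which are those with $g<1/2$. Corollary \ref{cor:action} and Lemma \ref{lem:g}(3) complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:path}]
A small real perturbation of $P'$ does not change the class of $c_{P'}$. By transversality it does not change the homeomorphism type of $S(P',A)$. So we may assume that the list of $2s$ forms $(P,P')$ is in general position. Lemma \ref{lem:potential} then gives one potential for which both $P$ and $P'$ satisfy \eqref{eq:orth}.

Apply Proposition \ref{prop:cross} to $P$ and to $P'$. Run the first family backwards and then the second forwards. This gives a family of marked spheres from $L_P$ to $L_{P'}$ over a loop in $U$ based at $-\ii G$. We may parametrize the loop smoothly. By hypothesis it is the bottom edge of a smooth map $[0,1]^2\to U$ that equals $-\ii G$ on the other three edges. Extend the family over the square by Proposition \ref{prop:lift}. Along those three edges we obtain a family of marked spheres for the fixed list $-\ii G$ that joins $L_P$ to $L_{P'}$. By Propositions \ref{prop:invariance} and \ref{prop:cross},
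\[
\HH_*(S(P,A))\cong\HH_A(-\ii G;\Sigma^-,L_P)\cong\HH_A(-\ii G;\Sigma^-,L_{P'})\cong\HH_*(S(P',A)).\qedhere
\]
\end{proof}

\section{Algorithmic Preliminaries}\label{sec:algo}

The \emph{cost} of an integer polynomial is the number of ring operations needed to obtain it from the variables and the constant $1$. Determinants and characteristic polynomials have cost polynomial in the size of the matrix \cite{Be84}. If a polynomial has degree at most $b$ in a variable $T$, computing modulo $T^{b+1}$ gives all its coefficients with respect to $T$ and multiplies the cost by $O(b^2)$.

\subsection{Determining sign tables}

The next lemma is a non-adaptive form of sign determination \cite{BKR86,CR88}. The adaptive choice of products in those algorithms is replaced by a small-bias family in the sense of \cite{NN93}.

\begin{lemma}\label{lem:tab}
Let $\EE\subset\Z[Y_1,\dots,Y_p,T]$ consist of $r$ polynomials of degree at most $b\ge2$ and cost at most $c\ge1$. There is a family $\Tab_T(\EE)\subset\Z[Y_1,\dots,Y_p]$ of $(rb)^{O(1)}$ polynomials, of degree $b^{O(1)}$ and cost $cb^{O(1)}$, with the following property. If its members have the same signs at $y,y'\in\re^p$, then there is an increasing homeomorphism $h$ of $\re$ with
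\[
\sign f(y,t)=\sign f(y',h(t))\qquad\text{for all }f\in\EE,\ t\in\re .
\]
\end{lemma}

\begin{proof}
Enlarge $\EE$ so that it contains $1$ and is closed under $\partial/\partial T$. Put the coefficients of its members with respect to $T$ in $\Tab_T(\EE)$. Their signs determine the degrees in $T$ after specialization.

For $\alpha\in\{\pm1\}^{n+1}$ and $E\subset\{0,\dots,n\}$ write $\alpha^E=\prod_{j\in E}\alpha_j$. For each $1\le n\le b$ choose a list $\mathcal B_n$ of $O(n^3)$ sets $E$ such that the average of $\alpha^E$ over $\mathcal B_n$ has absolute value at most $1/(2n)$ for all $\alpha\ne(1,\dots,1)$. A random list has this property with positive probability, by Hoeffding's inequality.

A function $\mu$ on $\{\pm1\}^{n+1}$ supported on at most $n$ points is determined by the sums $\sum_\alpha\mu(\alpha)\alpha^E$, $E\in\mathcal B_n$. Indeed, let $\nu$ be the difference of two such functions with the same sums, and let $|\nu|$ be largest at $\alpha_0$. Averaging the identities $\alpha_0^E\sum_\alpha\nu(\alpha)\alpha^E=0$ gives $|\nu(\alpha_0)|\le\frac{2n-1}{2n}|\nu(\alpha_0)|$, so $\nu=0$.

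Now let $f$ be the truncation to degree $n$ in $T$ of a member of $\EE$, let $g\in\EE$, and let $E\in\mathcal B_n$. With a new variable $\eps$, put $g_E=g\prod_{j\in E}f^{(j)}(T+\eps)$. Form the Hermite matrix
\[
\Bigl(\sum_{f(\zeta)=0}g_E(\zeta)\,\zeta^{j+l}\Bigr)_{0\le j,l<n},
\]
where the sum is over the complex roots with multiplicity. By Newton's identities its entries become integer polynomials in $Y,\eps$ after multiplication by an even power, of exponent $O(b^2)$, of the leading coefficient of $f$. Put in $\Tab_T(\EE)$ the coefficients with respect to $\eps$ of all coefficients of the characteristic polynomial of the resulting matrix. The bounds on number, degree and cost are clear.

Specialize $Y$ to $y$, and let $f\in\EE$ have degree $n\ge1$ after specialization. By Descartes' rule, the signs of $\Tab_T(\EE)$ determine the signatures of the above matrices for small $\eps>0$. By Hermite's theorem \cite[Chapter 4]{BPR06}, these signatures are
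\[
\sum_{\xi\in\re,\ f(\xi)=0}\sign g(\xi)\cdot\alpha(\xi)^E ,
\]
where $\alpha(\xi)$ lists the signs of $f,f',\dots,f^{(n)}$ immediately to the right of $\xi$. By Thom's lemma, a sign condition on these polynomials is realized on an interval, so distinct roots have distinct vectors $\alpha(\xi)$. By the property of $\mathcal B_n$ we recover the vectors $\alpha(\xi)$, using $g=1$, and then the sign of every $g\in\EE$ at the root with a given vector. We thus know the sign vectors of $\EE$ at all real roots of its non-constant members.

By Thom's lemma again, distinct roots have distinct sign vectors. To order two of them, take a member of least degree on which they differ. Its derivative has a constant non-zero sign between them, and this sign decides the order. The sign of a member on an interval adjacent to a root is given by its first non-vanishing derivative at the root. If there are no roots, it is given by the leading coefficient. So the whole sequence of sign vectors along the line is determined, and this gives $h$.
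\end{proof}

\subsection{A polynomial that certifies general position}

\begin{lemma}\label{lem:disc}
For each $I\subset\{1,\dots,s\}$ with $1\le\#I\le k+1$ there is a non-zero homogeneous integer polynomial $\Delta_I$ on $V$, of degree and cost $d^{O(k)}$, such that the product $\Delta=\prod_I\Delta_I$ vanishes outside $U$.
\end{lemma}

\begin{proof}
For $\#I=k+1$, Definition \ref{def:general}(1) and Euler's identity exclude non-zero common zeros. So larger sets $I$ need not be considered. Introduce variables $\Lambda_j$, $j\in I$, and put $W_l=\sum_{j\in I}\Lambda_j\,\partial P_j/\partial X_l$. Conditions (1) and (2) for $I$ say respectively that the systems
\[
\{P_j\ (j\in I),\ W_l\}\qquad\text{and}\qquad\{q,\ P_j\ (j\in I),\ X_lW_{l'}-X_{l'}W_l\}
\]
have no zero in $\mathbb P^k\times\mathbb P^{\#I-1}$. All these forms have bidegree at most $(d,1)$.

Put $m=k+\#I$. Such a system has no zero if and only if its ideal contains every form of bidegree $(md,m)$. One direction is clear. For the other, $m$ general elements of bidegree $(d,1)$ in the ideal have no common zero, so their Koszul complex of sheaves is exact. After twisting by $\mathcal O(md,m)$, its terms are sums of the sheaves $\mathcal O(ld,l)$, $0\le l\le m$, which have no higher cohomology. Hence the complex of global sections is exact.

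Each condition therefore says that a matrix has full row rank. Its rows are indexed by the monomials of bidegree $(md,m)$, and its columns by the monomial multiples of the generators. As $m\le2k+1$, it has $\binom{md+k}{k}\binom{m+\#I-1}{m}=d^{O(k)}$ rows and $d^{O(k)}$ columns. Each column is constant or linear in $P$. Since $U\ne\emptyset$, each of the two matrices has a maximal minor that is not identically zero. Let $\Delta_I$ be the product of two such minors.
\end{proof}

\subsection{Braids}\label{subsec:braids}

Let $n=\deg\Delta=(sd)^{O(k)}$. From now on $G$ is an integer list, positive on $\Sigma$, with $\Delta(G)\ne0$. For every $P\in V$ the polynomial $z\mapsto\Delta(P+zG)$ has degree $n$ and leading coefficient $\Delta(G)$. Let $\ZZ(P)\subset\C$ be its set of roots. We call a real list $P$ \emph{regular} if $\ZZ(P)$ misses the imaginary axis. In that case $c_P$ lies in $U$.

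Let $\nu$ be the maximum of $\#\ZZ(P)$ over $V$. A principal subresultant coefficient of $\Delta(P+zG)$ and its derivative gives a polynomial $\Theta$ on $V$, of degree at most $2n^2$, such that $\#\ZZ(P)=\nu$ exactly when $\Theta(P)\ne0$. Fix an integer list $B$ with $\Theta(B)\ne0$. A non-zero polynomial does not vanish on an integer box whose side exceeds its degree. So $B$ and $G$ can be chosen with coefficients of bit length $(sd)^{O(k)}$; for $G$, use a box centred at a large multiple of $(q^{d/2},\dots,q^{d/2})$.

For integers $0\le m\le2n^2$ and $\tau\in[0,1]$ put
\[
w_m(\tau)=\tau+\ii m\tau(1-\tau),\qquad P_{m,\tau}=(1-w_m(\tau))B+w_m(\tau)P .
\]
The polynomial $w\mapsto\Theta((1-w)B+wP)$ has at most $2n^2$ roots, and the arcs $w_m((0,1))$ are pairwise disjoint. So for every $P$ some $m$ is \emph{good}, in the sense that $\#\ZZ(P_{m,\tau})=\nu$ for $0\le\tau<1$.

We say that two finite subsets of $\C$ have the \emph{same pattern} if some bijection between them preserves all comparisons of real parts, all comparisons of imaginary parts, and the sign of each real part. Such a bijection is unique.

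\begin{proposition}\label{prop:braid}
Let $P$ be regular, let $m$ be good for $P$, and let $P'$ be real. Suppose that for some increasing homeomorphism $h$ of $[0,1]$ the sets $\ZZ_\tau=\ZZ(P_{m,\tau})$ and $\ZZ'_\tau=\ZZ(P'_{m,h(\tau)})$ have the same pattern for all $\tau$. Then $P'$ is regular, and $c_P,c_{P'}$ are homotopic in $U$ with fixed end points.
\end{proposition}

\begin{proof}
Regularity of $P'$ follows from the case $\tau=1$. Choose $\tau_1<1$ such that $\ZZ_\tau$ and $\ZZ'_\tau$ miss the imaginary axis for $\tau_1\le\tau\le1$. For $\tau\le\tau_1$ both sets have exactly $\nu$ points, so these points move continuously.

Let $\beta_\tau:\ZZ_\tau\to\ZZ'_\tau$ be the bijection given by the pattern. List the real parts of the points of $\ZZ_\tau$, with repetitions, as $x_1\le\dots\le x_\nu$, and their imaginary parts as $y_1\le\dots\le y_\nu$. Do the same for $\ZZ'_\tau$. All these numbers are continuous in $\tau$, and $\beta_\tau(x_j+\ii y_l)=x'_j+\ii y'_l$ whenever $x_j+\ii y_l\in\ZZ_\tau$. As there are finitely many pairs $(j,l)$, the point $\beta_\tau(z)$ is continuous in $(\tau,z)$. For $r\in[0,1]$ put
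\[
\ZZ_{r,\tau}=\{(1-r)z+r\beta_\tau(z)\mid z\in\ZZ_\tau\}.
\]
This set has the same pattern as $\ZZ_\tau$. In particular it has $\nu$ points, and $\ZZ_{r,\tau_1}$ misses the imaginary axis. Also $\ZZ_{r,0}=\ZZ(B)$ for all $r$.

Compactify $\C$ to a disc by a circle at infinity. By isotopy extension \cite[Chapter 4]{Bi74}, there is a continuous family of homeomorphisms $f_{r,\tau}$ of the disc, fixing its boundary pointwise, with $f_{r,0}={\rm id}$ and $f_{r,\tau}(\ZZ(B))=\ZZ_{r,\tau}$. The map
\[
\Psi_\tau(z)=\frac{P_{m,\tau}+zG}{\sqrt{1+|z|^2}}
\]
extends continuously to the disc, with boundary values $e^{\ii\theta}G$ that do not depend on $\tau$. It sends the complement of $\ZZ_\tau$ into $U$. Define $\Psi'_\tau$ in the same way from $P'_{m,h(\tau)}$, and note that $\Psi'_0=\Psi_0$.

Let $\gamma$ be the diameter from $+\ii\infty$ to $-\ii\infty$. We have the following homotopies in $U$ with fixed end points:
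\[
c_P=\Psi_1\gamma\ \simeq\ \Psi_{\tau_1}\gamma\ \simeq\ \Psi_0f_{0,\tau_1}^{-1}\gamma\ \simeq\ \Psi_0f_{1,\tau_1}^{-1}\gamma\ \simeq\ \Psi'_{\tau_1}\gamma\ \simeq\ \Psi'_1\gamma=c_{P'} .
\]
The first and the last come from the choice of $\tau_1$. The second is given by $\Psi_\tau f_{0,\tau}f_{0,\tau_1}^{-1}\gamma$, the third by $\Psi_0f_{r,\tau_1}^{-1}\gamma$, and the fourth by $\Psi'_\tau f_{1,\tau}f_{1,\tau_1}^{-1}\gamma$.
\end{proof}

\section{Algorithm for determining all the homology groups of a semi-algebraic set}\label{sec:main}

\subsection{Construction of the test polynomials}

\begin{proposition}\label{prop:sphere}
There is a family $\FF_0$ of $(sd)^{O(k)}$ integer polynomials on $V$, of degree $d^{O(k)}$ and cost $(sd)^{O(k)}$, with the following property. If $P$ is regular, $P'$ is real, and $\FF_0$ has the same signs at $P$ and $P'$, then $\HH_*(S(P,A))\cong\HH_*(S(P',A))$ for every lower set $A$.
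\end{proposition}

\begin{proof}
For $0\le m\le2n^2$ let $\EE_m$ consist of the real and imaginary parts of all the polynomials
\[
\Delta_I\bigl(P_{m,T}+(Z_1+\ii Z_2)G\bigr),
\]
where $T,Z_1,Z_2$ and the coefficients of $P$ are real variables. Let $\FF_0$ be the union over $m$ of the families
\[
\Tab_T\Bigl(\{T,T-1\}\cup\Tab_{Z_1}\bigl(\{Z_1\}\cup\Tab_{Z_2}(\EE_m\cup\Tab_{Z_1}(\EE_m))\bigr)\Bigr).
\]
The members of $\EE_m$ have degree $d^{O(k)}$, and Lemma \ref{lem:tab} is applied four times. This gives the stated bounds.

Let $m$ be good for $P$. Applying Lemma \ref{lem:tab} from the outside in, we obtain increasing homeomorphisms of $\re$ as follows: a map $h$ fixing $0$ and $1$; for each $\tau$ a map $h_\tau$ fixing $0$; and for each $(\tau,x)$ a map $h_{\tau,x}$. They are such that $\EE_m\cup\Tab_{Z_1}(\EE_m)$ has the same signs at
\[
(P,\tau,x,y)\qquad\text{and}\qquad(P',h(\tau),h_\tau(x),h_{\tau,x}(y)).
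\]
So $x+\ii y\mapsto h_\tau(x)+\ii h_{\tau,x}(y)$ is a bijection from $\ZZ(P_{m,\tau})$ to $\ZZ(P'_{m,h(\tau)})$ that preserves comparisons and signs of real parts.

The signs of $\Tab_{Z_1}(\EE_m)$ at $(P,\tau,y)$ decide whether $y$ is the imaginary part of some point of $\ZZ(P_{m,\tau})$. Hence, for every $x$, the map $h_{\tau,x}$ sends the $l$-th smallest imaginary part occurring in the first set to the $l$-th smallest occurring in the second. So the bijection also preserves comparisons of imaginary parts, and the two sets have the same pattern. Now apply Proposition \ref{prop:braid} and Theorem \ref{thm:path}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Adding a dummy variable and increasing $d$ by one if necessary, we may assume that $k\ge2$ and that $d$ is even. Suppose first that $\R=\re$, and let $S=\RR(\Phi,\PP)$. We introduce positive parameters, each sufficiently small with respect to those introduced before it.

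\emph{Step 1: a compact set.} Suppose that $\Phi=\Phi_1\wedge\neg\Phi_2$ is locally closed. Write $\neg\Phi_2$ with conjunctions and disjunctions of atoms $\pm P_j>0$. Replace these atoms by the functions $\pm P_j$, and $\wedge,\vee$ by $\min,\max$. Let $f$ be the minimum of the resulting function and $1/(1+|x|^2)$, restricted to $\RR(\Phi_1,\PP)$. Then $S=\{f>0\}$. By Proposition \ref{prop:small}, the compact set $K=\{f\ge\delta\}$ has the same homology as $S$. If $\Phi$ is arbitrary, let $K$ be the set of Theorem \ref{thm:GV} with $m=\ell+1$. It has the same homology as $S$ up to dimension $\ell$.

In both cases $K$ is defined by a closed formula that depends only on $\Phi$. The list of polynomials used does not depend on $\Phi$, and their coefficients are affine functions of $\PP$ and the parameters. There are $O(s)$ polynomials and one parameter in the first case. There are $O(s(\ell+1))$ polynomials and $2\ell+4$ parameters in the second.

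\emph{Step 2: the sphere.} Let $F$ consist of the homogenizations in degree $d$ of these polynomials, their negatives, and the form $\eps'q^{d/2}-X_0^d$, where $\eps'$ is a new parameter. Write the formula for $K$ in the atoms $F_j\le0$, and add the condition that the last form is $\le0$. This defines a set $S(F,A)$, where the lower set $A$ depends only on $\Phi$. As $K$ is compact and $d$ is even, central projection identifies $S(F,A)$ with two disjoint copies of $K$.

\emph{Step 3: regularity.} Take $G$ and $\FF_0$ for lists of the length of $F$, and put $\widetilde F=F-\eps''G$ with a last parameter $\eps''$. Since $\ZZ(\widetilde F)=\ZZ(F)+\eps''$, the list $\widetilde F$ is regular. The sets $S(F,A)$ and $S(\widetilde F,A)$ are the sublevel sets at $0$ and $\eps''$ of one function, built from the $F_j/G_j$ by $\min$ and $\max$. By Proposition \ref{prop:small},
\begin{equation}\label{eq:double}
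\HH_*(S(\widetilde F,A))\cong\HH_*(K)\oplus\HH_*(K).
\end{equation}

\emph{Step 4: the family.} For $f\in\FF_0$, expand $f(\widetilde F)$ as a polynomial in the parameters. Let $\FF$ consist of all the coefficients. They are integer polynomials in $\PP$ of degree $d^{O(k)}$. With $p$ parameters, the number of polynomials and their cost grow by a factor $d^{O(kp)}$. We have $p=3$ for locally closed formulas and $p=2\ell+6$ in general. This gives (1) and (2).

The sign of $f(\widetilde F)$ is the sign of its first non-zero coefficient in a fixed lexicographic order. Suppose that $\FF$ has the same signs at $\PP$ and $\PP'$, and choose the parameters small enough for both lists. Then $\FF_0$ has the same signs at $\widetilde F$ and $\widetilde F'$. By Proposition \ref{prop:sphere} the groups \eqref{eq:double} agree for $\PP$ and $\PP'$. A finitely generated abelian group $H$ is determined by $H\oplus H$, so (3) follows for $\R=\re$.

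\emph{Step 5: other real closed fields.} Fix $\Phi$. Hardt's theorem over the field of real algebraic numbers gives a finite semi-algebraic partition of the coefficient space, over each part of which the sets $\RR(\Phi,\PP)$ form a trivial family. The partition and the trivializations extend to every real closed field, with the same homology groups. Property (3) says that two parts with different homology groups never meet the same sign condition on $\FF$. This is a first-order sentence, so it transfers from $\re$ to $\R$.
\end{proof}

Corollary \ref{cor:param} follows by taking $\ell=k$ and substituting for $Y$ the coefficients of the polynomials that define $S_y$. These coefficients have degree at most $d$ in $y$. The set in question is a union of realizations of sign conditions on the resulting polynomials.

\subsection{The algorithm}

\begin{algorithm}[All Homology Groups]\label{alg:main}\leavevmode
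\begin{description}
\item[Input:] a locally closed formula $\Phi$ and a list $\PP\in\R^N$.
\item[Output:] the groups $\HH_0(\RR(\Phi,\PP)),\dots,\HH_k(\RR(\Phi,\PP))$.
\item[Procedure:]
\item[Step 1] (This step does not use $\PP$.) Construct $\FF$. For each realizable sign condition $\sigma$ on $\FF$, compute a list $\PP_\sigma$ with real algebraic coefficients that realizes it. Compute the homology of $\RR(\Phi,\PP_\sigma)$ by triangulation, and store it in a table under $\sigma$.
\item[Step 2] Evaluate the members of $\FF$ at $\PP$ and record their signs.
\item[Step 3] Output the corresponding entry of the table.
\end{description}
\end{algorithm}

\begin{proof}[Proof of correctness]
If Step 2 finds $\sigma$, then $\FF$ has the same signs at $\PP$ and $\PP_\sigma$. Apply Theorem \ref{thm:main}(3).
\end{proof}

\begin{proof}[Complexity analysis]
Step 2 uses $(sd)^{O(k)}$ ring operations and sign tests, and no other step involves the coefficients of $\PP$. Steps 2 and 3 therefore form an algebraic computation tree of that depth. If $d\ge\max(s,k^2)$, then $N\ge(d/k)^k\ge d^{k/2}$, so the depth is $N^{O(1)}$. This proves Corollary \ref{cor:tree}.

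In Step 1, the choices made in Section \ref{sec:algo} can be found by exhaustive search. The sample points are computed with $(sd)^{O(kN)}$ operations, and each triangulation takes $(sd)^{2^{O(k)}}$ operations on real algebraic numbers \cite{BPR06}. The total is $2^{(sd)^{O(k)}}$ bit operations, times a polynomial in the length of $\Phi$.
\end{proof}

\subsection{Sharpness of the degree bound}

\begin{proposition}\label{prop:lower}
Let $s>k$, and let $\FF$ be any finite family satisfying Theorem \ref{thm:main}(3). Then some member of $\FF$ has degree at least $(k+1)d^k$, and the degrees of the non-zero members add up to at least $\binom{s}{k+1}(k+1)d^k$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the product of the non-zero members of $\FF$. Fix a set $I$ of $k+1$ indices. The resultant of the $P_j$, $j\in I$, is irreducible of degree $(k+1)d^k$ \cite[Chapter 13]{GKZ}. Let $W\subset\re^N$ be the set of lists for which these polynomials have a common real zero. It lies in the resultant hypersurface, so it has empty interior. Membership in $W$ is decided by the signs of $\FF$, which are locally constant where $\Pi\ne0$. Hence $\Pi$ vanishes on $W$.

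The set $W$ is the image of a real affine space under a polynomial map: choose the common zero, and solve for the constant terms. The complexification of this map has dense image in the resultant hypersurface. So the resultant divides $\Pi$, and therefore divides a non-zero member of $\FF$. Different sets $I$ give different irreducible factors.
\end{proof}

\section{Implementation and Practical Aspects}\label{sec:practical}

Algorithm \ref{alg:main} is not practical. The four applications of Lemma \ref{lem:tab} make the constant in the exponent large, and our bound for Step 1 is doubly exponential.

The results settle the order of the degree needed to separate homology types, and show that $(sd)^{O(k)}$ operations on the coefficients suffice for locally closed formulas. Three questions are left open here. The first is whether the homology can be recovered from the braid of Section \ref{subsec:braids} in time polynomial in its size. Our proof gives no control on the complexity of the transported spheres, so it does not provide such a procedure. The second is whether the bound $s^{O(k)}d^{O(k^2)}$ on the number of tests needed for all the groups of an arbitrary formula can be lowered to $(sd)^{O(k)}$. The loss comes only from the nested parameters in Theorem \ref{thm:GV}. The third is whether polynomials of degree $d^{O(k)}$ also determine the homotopy type.

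\end{document}
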